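\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Zt}{\mathbb{Z}/2}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cMb}{\overline{\mathcal{M}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\Zb}{\overline{Z}}
\newcommand{\Hb}{\overline{H}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Pic}{Pic}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}
\title{The number of sections of a theta characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Gaussian map of a theta characteristic on a curve of
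genus $g$ is injective away from a subset of the moduli space whose
codimension is linear in $g$. This determines, for all $g$ and $r$, the
order of magnitude of the codimension of the locus of theta
characteristics with $r+1$ sections: it is $\min(r^2,g)$. The proof
combines a degeneration theorem for subvarieties of small codimension in
$\cM_g$ with an estimate for sums of skew forms of rank two.
\end{abstract}

\section{Introduction}

\subsection{Statement of the problem}

\subsubsection{}

Let $C$ be a smooth complex projective curve of genus $g\ge 2$ and let $L$
be a theta characteristic on it, $L^2\cong K_C$. The pairs $(C,L)$ form an
unramified cover $\cS_g$ of the moduli stack $\cM_g$. The parity of
$h^0(L)$ is locally constant on $\cS_g$, see \cite{At,Mum}. When $L$ is
pulled back under a covering with odd ramification, this parity can be read
off from the monodromy. This was done by Serre \cite{Se} and, in terms of
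the Sergeev group, by Eskin, Okounkov, and Pandharipande \cite{EOP}.

The integer $h^0(L)$ itself is not topological. We ask how large it can be
along a subvariety of $\cS_g$ of given codimension.

\subsubsection{}

For $r\ge1$, set
$$
\cS_g^r=\left\{(C,L)\,:\, h^0(L)\ge r+1,\quad
h^0(L)\equiv r+1 \bmod 2\right\}.
$$
Harris \cite{Har} showed that every component of $\cS_g^r$ has codimension
at most $\binom{r+1}{2}$. Equality cannot always hold: for $g\ge 2r+1$ the
locus $\cS^r_g$ contains a family of hyperelliptic curves of codimension
$g-2$.

Teixidor i Bigas \cite{T1} determined the dimension of $\cS^r_g$ for
$r\le 4$ and proved the general lower bound $2r-1$ for its codimension. She
also proved irreducibility for $r=1$ in \cite{T2}. Following work of Farkas
\cite{F1}, Benzo \cite{Be} showed that \emph{some} component has codimension
$\binom{r+1}{2}$ when $g\ge\binom{r+2}{2}$, see also \cite{HT}. In Section 6
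of \cite{F2}, Farkas asks whether $\cS^r_g$ is pure-dimensional, or even
irreducible, in that range.

\subsection{The Gaussian map}

\subsubsection{}\label{sG}

Near a point $(C,L)\in\cS_g$ there is a holomorphic map
$$
\phi:\cS_g\to\Lambda^2H^0(L)^*\,,
$$
vanishing at this point, whose corank computes $h^0$, see \cite{Mum,Har}.
The Pfaffians of $\phi$ give $\cS_g^r$ its scheme structure. By a theorem of
Nagaraj \cite{Na}, the kernel of $d\phi$ is the annihilator of the image of
the \emph{Gaussian map}
$$
\psi_L:\Lambda^2H^0(L)\to H^0(K_C^2)\,,\quad s\wedge t\mapsto s\,dt-t\,ds\,.
$$
Thus $\psi_L$ is injective exactly when $\phi$ is a submersion at $(C,L)$.
This is an open condition. Where it holds, the stratification of $\cS_g$ by
$h^0$ is locally that of skew matrices by rank.

\subsubsection{}

Our main result is the following

\begin{Theorem}\label{t1}
Let $Z\subset\cS_g$ be an irreducible closed subvariety of codimension $c$,
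where
$$
g\ge 40\,(c+1)\,.
$$
Then $\psi_L$ is injective at the general point of $Z$. In particular, at
this point
\begin{equation}\label{bound}
\binom{h^0(L)}{2}\le c\,.
\end{equation}
\end{Theorem}

The last assertion holds because $\phi$ vanishes on $Z$ near a general
point. No bound on $h^0(L)$ is assumed. The linear dependence on $g$ is best
possible: every hyperelliptic curve of genus $g\ge7$ has a theta
characteristic with $h^0=4$, and its Gaussian map has rank $5$.

\subsubsection{}

Applying \eqref{bound} to a component of $\cS^r_g$ and comparing with the
bound of Harris, we obtain

\begin{Corollary}\label{c1}
Every component of $\cS_g^r$ of codimension at most $g/40-1$ is generically
reduced of codimension exactly $\binom{r+1}{2}$. For all $r\ge1$ and
$g\ge2r+1$,
$$
\min\left\{\binom{r+1}{2},\,\frac g{40}-1\right\}\le\codim\cS_g^r\le
\min\left\{\binom{r+1}{2},\,g-2\right\}.
$$
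\end{Corollary}

For example, when $r$ is of order $\sqrt g$, the lower bound of \cite{T1} is
of order $\sqrt g$, while the true codimension is of order $g$.

In the setting of \cite{EOP}, consider an irreducible family of coverings
$f$ with odd ramification, whose source curves have genus $g$ and fill a
subvariety of codimension $c\le g/40-1$ in $\cM_g$. For the general member,
the pulled back theta characteristic has at most $(1+\sqrt{1+8c})/2$
sections, whatever the degree and the monodromy of $f$.

\subsection{Degenerations}

\subsubsection{}

Let $X_0$ be an irreducible component of a stable curve $X$. A \emph{tripod}
on $X_0$ is another component of $X$ which is smooth and rational and meets
the rest of $X$ in three points, all lying on $X_0$. The geometric input for
Theorem \ref{t1} is the following statement about $\cM_g$ itself.

\begin{Theorem}\label{t2}
Let $Y\subset\cM_g$ be an irreducible closed subvariety of codimension $c$.
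Its closure $\Yb\subset\cMb_g$ contains a curve with at least $(g-3c-3)/2$
tripods on a single component.
\end{Theorem}

We prove it by pushing together branch points of a covering of the sphere.
This method is due to Diaz \cite{Di}, see also \cite{Lo,GV}. What we add is
an estimate of the genus lost in the process.

\subsubsection{}

Tripods provide nodes at which a theta characteristic is not locally free in
the limit. Opening such a node, with branches $p$ and $q$, changes $\phi$ to
first order by the form $\ev_p\wedge\ev_q$. Sufficiently many general forms
of this kind span $\Lambda^2H^0(L)^*$.

The difficulty is that $h^0$ may jump, in the limit, to a number of order
$g$. There are then far too few nodes. Section \ref{s3} shows that opening
some of them brings $h^0$ down to $O(\sqrt c\,)$, after which the remaining
ones suffice.

\subsection{An application}

The same argument answers the question of Farkas up to a constant factor in
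the range.

\begin{Theorem}\label{t3}
If $g\ge 40\,(r+1)^2$, then $\cS_g^r$ is irreducible and normal of
codimension $\binom{r+1}{2}$.
\end{Theorem}

The quadratic order cannot be improved, since the hyperelliptic locus
violates the conclusion for $2r+1\le g\le\binom{r+1}{2}+1$. We have not
optimized the constant $40$, and we do not reach the exact range
$g\ge\binom{r+2}{2}$.

\subsection{Conventions}

Three elementary facts will be used repeatedly, in both the algebraic and
the analytic setting.

First, a subvariety of codimension at most $c$ in a smooth variety meets any
smooth subvariety in codimension at most $c$, at every point of the
intersection.

Second, a subvariety of codimension at most $c$ in a product of $m$
irreducible varieties \emph{dominates} the product of some $m-c$ factors,
that is, its projection there contains an open set.

Third, consider a family of stable curves over a disc with smooth general
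fiber, and a component $X_0$ of the special fiber. The other components have
a negative definite intersection matrix and can be contracted. The result is
a normal surface, flat over the disc, with reduced and irreducible special
fiber. We call it the \emph{contraction onto} $X_0$.

\section{Proof of Theorem \ref{t2}}

\subsection{}

Fix $d\gg g$ and set $b=2g+d-1$. Let $H$ be the Hurwitz space of triples
$(C,p,f)$, where $C$ has genus $g$ and $f$ is a function on $C$ with a single
pole, of order $d$ at $p$, and with $b$ distinct ordered critical values
$v_1,\dots,v_b$. The space $H$ is smooth over $\cM_g$ and is a finite
covering of the complement of the diagonals in $\C^b$. Let $\Hb\to\C^b$ be
the normalization of $\C^b$ in $H$.

Given $w\in\Hb$, draw small disjoint discs around the distinct numbers among
the $v_i(w)$. The points of $H$ near $w$ form a connected set, so the
preimages of these discs have a well-defined topological type. Components of
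the preimages that are not discs will be called \emph{bubbles}.

Take the covering over the complement of the discs and fill it in by
standard branched discs. This gives a function $f_w$ on a smooth curve
$C_w$. The curve is connected because $f_w$ is totally ramified at infinity.
The boundary circles of the bubbles give marked points $x_1,\dots,x_a$ on
$C_w$. If the $j$th bubble has genus $g_j$ and $a_j$ boundary circles, then
\begin{equation}\label{loss}
g-g(C_w)=\sum_j h_j\,,\qquad h_j=g_j+a_j-1\ge1\,.
\end{equation}

As points of $H$ tend to $w$, these circles are pinched. Hence, if
$g(C_w)\ge1$, then $C_w$ is the normalization of a component of the stable
limit and the $x_i$ are the preimages of the nodes. This is the usual
description of admissible covers \cite{HM}.

\subsection{}

We say that an irreducible closed subvariety $Y'\subset\cM_{\gamma,a}$
\emph{occurs} in $\Yb$ if its general point is the normalization of a
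component of a curve in $\Yb$, marked at the preimages of the nodes. The
gluing maps are proper. So, in this case, every point of the closure of $Y'$
in $\cMb_{\gamma,a}$ can be completed to a curve in $\Yb$ by gluing at the
marked points.

Assume $c\le g-3$. By \cite{Di}, a complete subvariety of $\cM_g$ has
dimension at most $g-2$. Therefore $\Yb$ contains singular curves.

\begin{Lemma}\label{l1}
Let $g-h$ be the largest geometric genus of a component of a singular curve
in $\Yb$. Then $h\le c+1$ and, for some $a$, a subvariety of $\cM_{g-h,a}$ of
codimension at most $c+1-h$ occurs in $\Yb$.
\end{Lemma}

\begin{proof}
Set $\gamma=g-h$. Choose a family over a disc, with general fiber in $Y$,
whose special fiber has a component $X_0$ of geometric genus $\gamma$.
Contract it onto $X_0$. For large $d$, the new special fiber carries a
function with a single pole, of order $d$ at a smooth point, which vanishes
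at $2g$ smooth points and at the image of a node lying on $X_0$. Since the
relevant $H^1$ vanishes, it is a limit of functions on smooth fibers that
define points of $H$.

In this way we get a point $w\in\Hb$ with $g(C_w)=\gamma$ and with a bubble
over $0$. It lies in the closure $W_0$ of a component of the preimage of
$Y$, and $\dim W_0=b-c$.

For $w'\in W_0$ near $w$, the function $f_{w'}$ has at least $2g$ distinct
unmarked zeros, and $g(C_{w'})\ge\gamma$. By the maximality of $\gamma$, the
genus of $C_{w'}$ is either $g$ or $\gamma$.

Construct a chain $W_0\supset W_1\supset\cdots$ through $w$ as follows.
Choose an index $i$ such that $v_i$ vanishes at $w$ but not identically on
$W_k$, and let $W_{k+1}$ be a component of $W_k\cap\{v_i=0\}$ containing $w$.
If no such index remains, then the points of $W_k$ near $w$ have a bubble
over $0$. Hence there is a $k$ for which the general genus is $g$ on $W_k$
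and $\gamma$ on $W_{k+1}$. We have
$$
\dim W_{k+1}=2g+d-2-c-k\,.
$$

At the general point of $W_k$ there are no bubbles and at least $k$ of the
$v_i$ vanish. So the function has at most $d-k$ distinct zeros. It follows
that, at a general point $w'\in W_{k+1}$, the preimage of the disc around $0$
has $z\le d-k$ components. Let $\beta$ of these be bubbles.

The data $(C_{w'},x_i,p,f_{w'})$ determine the set of values $v_i$, and hence
determine $w'$ up to finitely many choices. We fix $(C_{w'},x_i)$ and count
the parameters in $(p,f_{w'})$. For each bubble not over $0$, identify its
marked points to one point with independent branches. This gives a curve
$\widehat C$ of arithmetic genus
$$
\widehat g=\gamma+\sum_{j\text{ not over }0}(a_j-1)\le g\,.
$$
The function $f_{w'}$ descends to $\widehat C$ and is invertible at the
singular points, so its divisor is trivial in $\Pic\widehat C$.

The moving points of this divisor are the pole and the $z-\beta\ge2g$
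unmarked zeros. A nonzero dualizing form on $\widehat C$ cannot vanish at all
of them. So the Abel--Jacobi map is a submersion, and triviality of the
divisor imposes $\widehat g$ conditions. Allowing for the scale of the
function, we find at most $z-\beta+2-\widehat g$ parameters.

Consequently, the image of $W_{k+1}$ in $\cM_{\gamma,a}$ has dimension at
least $2g-c-4+\beta+\widehat g$. Its codimension is at most
$$
c+1-2h+\sum_{j\text{ over }0}(a_j-1)+\#\{j\text{ not over }0\}\le c+1-h\,,
$$
where the inequality follows from \eqref{loss}. This count holds for all
$\gamma$ and $a$, if $\cM_{\gamma,a}$ is regarded as a stack of dimension
$3\gamma-3+a$. Thus $h\le c+1$. In particular $\gamma\ge2$, so the image
occurs in $\Yb$.
\end{proof}

\subsection{}

\begin{Lemma}\label{l2}
If $c\le g-3$, then a subvariety $Y'\subset\cM_{g-h,a}$ of codimension $c'$,
with $h\ge1$ and $g-h\ge2$, occurs in $\Yb$, such that either
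\begin{enumerate}
\item[(i)] $h=1$, $a=2$, $c'\le c$, and the two marked points are glued to
each other, or
\item[(ii)] $c'\le c-h/2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $\Yb$ contains an irreducible curve with exactly one node, then a
component of $\Yb\cap\Delta_0$ through it gives (i). Assume it does not. If
$h\ge2$ in Lemma \ref{l1}, we get (ii). Otherwise, $\Yb$ contains a smooth
curve of genus $g-1$ with an elliptic tail.

A component of $\Yb\cap\Delta_1$ through this point has codimension at most
$c$ in $\cM_{g-1,1}\times\cMb_{1,1}$. If its projection to the first factor
has codimension less than $c$, we get (ii). If not, the component is a
product with $\cMb_{1,1}$, and so contains a smooth curve with a nodal tail.

Take a component of $\Yb\cap\Delta_0$ through the latter point. It has
dimension $3g-4-c$. By our assumption, its general curve still has a nodal
tail. This gives a subvariety of $\cM_{g-1,1}$ of codimension $c-1$.
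\end{proof}

\subsection{}

Define the \emph{weight} of $(X,X_0)$ to be twice the number of tripods on
$X_0$, plus $1$ if $X_0$ is singular. We prove by induction on $g$ that $\Yb$
contains a curve of weight at least $g-3c-2$. This implies Theorem \ref{t2}.

We may assume $g\ge3c+3$, so Lemma \ref{l2} applies. Let $c'-e$ be the
codimension of the image of $Y'$ in $\cM_{g-h}$. By induction, the closure of
this image contains a curve $(X,X_0)$ of weight at least
$$
g-h-3(c'-e)-2\,.
$$
The general fiber of $Y'$ over its image has codimension $e$. So some $a-e$
of the marked points move freely, and in the closure of $Y'$ we can place
them anywhere on $X$.

Place them at general points of $X_0$. Each of the other $e$ marked points
spoils at most one tripod or one node. After gluing, we get a curve in $\Yb$
of weight at least
$$
g-h-3c'-2+e\,.
$$
This is enough in case (ii), and in case (i) when $e\ge1$.

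In case (i) with $e=0$, both marked points are free and we need to gain one
unit of weight. If $X_0$ is smooth, we glue two general points of it. If
$X_0$ has a node, we put one marked point at the node, which inserts a
rational bridge, and glue it to a general point of $X_0$. The bridge becomes
a tripod. This completes the proof of Theorem \ref{t2}.

\section{Sums of skew forms}\label{s3}

\subsection{}

Let $U$ be a smooth irreducible algebraic curve, not necessarily complete,
and let $V$ be a space of regular functions on $U$ of dimension $N$. Given
$m$ pairs of points $x=(p_i,q_i)\in U^{2m}$, set
$$
A_x(\tau)=\sum_{i=1}^m\tau_i\,\ev_{p_i}\wedge\ev_{q_i}\in\Lambda^2V^*\,,
\quad\tau\in\C^m\,.
$$
For $n\equiv N\bmod2$, let $\kappa(m,n)$ be the codimension in $\C^m$ of the
cone
$$
\{\tau\,:\,\corank A_x(\tau)\ge n\}
$$
for general $x$. We set $\kappa(m,n)=\infty$ if $n>N$. For special $x$, the
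codimension can only be smaller.

\begin{Proposition}\label{p1}
If $\kappa(m,n)\le c$ and
\begin{equation}\label{mbig}
m>6c+N/2+6\sqrt{4c+1}\,,
\end{equation}
then $\binom n2\le2c$.
\end{Proposition}

The point is that \eqref{mbig} is linear in $N$, although $\Lambda^2V^*$ has
dimension quadratic in $N$.

\subsection{}

The proof rests on the following recursion.

\begin{Lemma}\label{l3}
For $1\le k\le n-1$, we have
$$
\kappa(m+2k-1,n)\ge\min\big\{\kappa(m,n+2),\ \kappa(m,n-2)+k\big\}\,.
$$
\end{Lemma}

\begin{proof}
Denote the left-hand side by $e$ and suppose that it is smaller than both
terms on the right. Fix a general $x\in U^{2m}$. Let $P=(U^2)^{2k-1}$
parametrize the positions $y$ of the additional pairs. The set
$$
\{(\tau,\tau',y)\,:\,\corank(A_x(\tau)+A_y(\tau'))\ge n\}
\subset\C^m\times\C^{2k-1}\times P
$$
has a component $\Sigma$ of codimension at most $e$. Being invariant under
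scaling of $(\tau,\tau')$, it meets $\{\tau'=0\}$. Let $\Sigma_0$ be a
component of the intersection, and let $\Theta\subset\C^m$ be the closure of
its projection.

The corank of $A_x$ is at least $n$ on $\Theta$. Hence
$$
e-k<\kappa(m,n-2)\le\kappa(m,n)\le\codim\Theta\le e<\kappa(m,n+2)\,.
$$
Two things follow for a general $\tau^0\in\Theta$. The kernel $K$ of
$A_x(\tau^0)$ has dimension exactly $n$. The fiber of $\Sigma_0$ over
$\tau^0$ has codimension at most $k-1$ in $P$, and so it dominates the
positions of some $k$ of the additional pairs.

For a position $y'\in U^{2k}$ of these $k$ pairs, consider
$$
\Sigma(y')=\{(\tau,\tau')\in\C^m\times\C^k\,:\,
\corank(A_x(\tau)+A_{y'}(\tau'))\ge n\}\,.
$$
Slicing $\Sigma$ shows that $\Sigma(y')$ has codimension at most $e$ at the
point $(\tau^0,0)$ for general $y'$. By semicontinuity, the same is true for
all $y'$.

Now take the pairs $(p,q_1),\dots,(p,q_k)$, where the $k+1\le n$ evaluations
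at $p,q_1,\dots,q_k$ are linearly independent on $K$. Then
$$
A_{y'}(\tau')=\ev_p\wedge\sum_j\tau'_j\ev_{q_j}
$$
has rank at most $2$. So $\Sigma(y')$ projects into the locus
$\{\corank A_x\ge n-2\}$.

For $\tau'\ne0$, the two factors of $A_{y'}(\tau')$ are independent on $K$.
The kernel of $A_x(\tau^0)+A_{y'}(\tau')$ is then their common kernel in $K$,
which has dimension $n-2$. Thus the fiber of $\Sigma(y')$ over $\tau^0$ is a
single point, and the image of $\Sigma(y')$ has dimension at least $m+k-e$.
This gives $\kappa(m,n-2)\le e-k$, a contradiction.
\end{proof}

\subsection{}

We now prove Proposition \ref{p1}. Let $n_0\equiv N\bmod 2$ be the smallest
positive integer with $\lfloor n_0^2/4\rfloor>c$. Then
$(n_0-2)^2\le4c+1$, and every $n\le n_0-2$ satisfies
$\binom n2\le2\lfloor n^2/4\rfloor\le2c$. So it is enough to show that
$\kappa(m,n_0)\le c$ implies
\begin{equation}\label{msmall}
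m\le6c+N/2+6(n_0-2)\,.
\end{equation}

For $n\equiv N\bmod2$, define
$$
k(n)=n-1\quad(2\le n\le n_0)\,,\qquad
k(n+2)=\lceil k(n)/2\rceil\quad(n\ge n_0)\,.
$$
Starting from $\kappa(m,n_0)\le c$, we apply Lemma \ref{l3} with $k=k(n)$ as
long as possible. Each step uses up $2k(n)-1$ pairs. It is either a step
\emph{up}, from $n$ to $n+2$, which keeps the bound on $\kappa$, or a step
\emph{down}, from $n$ to $n-2$, which lowers this bound by $k(n)$.

Since $\kappa\ge0$, the sum of $k(n)$ over all steps down is at most $c$. In
particular, we never reach $n\le1$, because this would cost
$$
(n_0-1)+(n_0-3)+\dots=\lfloor n_0^2/4\rfloor>c\,.
$$
Nor do we ever reach $n>N$. The process therefore stops only when it runs
out of pairs, and at most $2(n_0-2)$ pairs are then left.

The steps down use at most $2c$ pairs. Match steps up from $n$ to $n+2$ with
steps down from $n+2$ to $n$. Since $k(n)\le2k(n+2)$, the matched steps up
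use at most $4c$ pairs.

There remains at most one unmatched step up from each level $n_0+2j<N$. Since
$k(n_0+2j)\le1+(n_0-2)/2^j$, these steps use at most $N/2+4(n_0-2)$ pairs.
Adding up gives \eqref{msmall}.

\section{Proof of Theorem \ref{t1}}

\subsection{}

Theta characteristics correspond to quadratic forms $q_L$ on $H_1(C,\Zt)$
refining the intersection form. Johnson's formula \cite{Jo}, which is also
the starting point of \cite{EOP}, expresses $q_L$ through winding numbers.
For an annulus with coordinate $z$, it says that $q_L$ vanishes on the core
circle exactly when $\sqrt{dz}$ is a single-valued section of $L$. A node in
a degeneration of $(C,L)$ will be called \emph{bounding} if $q_L$ is zero on
its vanishing cycle.

\begin{Lemma}\label{l4}
There is a family of stable curves $\cX$ over a disc, with a family of theta
characteristics in $Z$ over the punctured disc, such that one component $X_0$
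of the special fiber has
$$
m\ge(g-4c-3)/2
$$
bounding nodes.
\end{Lemma}

\begin{proof}
Apply Theorem \ref{t2} to the image of $Z$ in $\cM_g$. We get a curve with
$T\ge(g-3c-3)/2$ tripods on one component. On its deformation space, replace
the smoothing parameter of each node by a square root $\tau_j$. The monodromy
on $H_1(C,\Zt)$ is then trivial. So $Z$ gives an analytic germ of codimension
$c$ at the origin, along which $q_L$ is constant.

The three vanishing cycles of a tripod are disjoint and add up to zero in
homology. Hence the three values of $q_L$ add up to zero, and at least one of
the nodes is bounding. Choose one such node on each tripod.

Intersect the germ with the locus where the $T$ chosen nodes persist. On a
component of this intersection, at most $c$ further coordinates $\tau_j$
vanish identically. So, at its general point, at least $T-c/2$ tripods have
one of their other two nodes smoothed. Each of these tripods has merged with
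the distinguished component, and its chosen node has become a node of that
component. Take an arc in the germ through this point.
\end{proof}

\subsection{}

\subsubsection{}

Let $\varepsilon$ be the coordinate on the disc and let $\cX'$ be the
contraction of $\cX$ onto $X_0$. The theta characteristic extends to a
coherent sheaf on $\cX$, see \cite{Co,Ja}, and hence to a reflexive sheaf
$\cL$ of rank one on $\cX'$.

The special fiber of $\cX'$ is irreducible and is the divisor of
$\varepsilon$. So, after multiplication by a power of $\varepsilon$, the
isomorphism $L^2\cong K$ extends over the locus where $\cX'$ is smooth over
the disc. It then extends to a pairing of $\cL$ with itself with values in
the relative dualizing sheaf, since that sheaf is reflexive.

A reflexive sheaf on a normal surface is Cohen--Macaulay. Therefore $\cL$ is
flat over the disc and its fibers are torsion free.

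\subsubsection{}

Near each of the $m$ bounding nodes, $\cX'$ has the form
$zz'=\tau_i(\varepsilon)^2$, and $\cL$ is generated by $\sqrt{dz}$ and
$\sqrt{dz'}$ near the two boundary circles. We cut out this neck and glue in
the \emph{handle}
\begin{equation}\label{handle}
(z-p_i)(z'-q_i)=\tau_i^2\,,
\end{equation}
where $p_i,q_i,\tau_i$ are small independent parameters. On the handle we
take the sheaf generated by $\sqrt{dz}$ and $\sqrt{dz'}$ with the relations
\begin{equation}\label{rel}
(z-p_i)\sqrt{dz'}=\sqrt{-1}\,\tau_i\sqrt{dz}\,,\qquad
(z'-q_i)\sqrt{dz}=-\sqrt{-1}\,\tau_i\sqrt{dz'}\,.
\end{equation}
This is the standard local model, see \cite{Co,Ja}. For $\tau_i\ne0$ it is a
theta characteristic on an annulus. For $\tau_i=0$ it is the direct image of
theta characteristics on the two branches.

We obtain a flat family of reduced irreducible curves $X_b$, with torsion
free sheaves $F_b$ and pairings $F_b\otimes F_b\to\omega_{X_b}$. Its base is
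a polydisc $B$ with coordinates $(\varepsilon,p_i,q_i,\tau_i)$. When
$\tau_i=0$, the space $H^0(F_b)$ does not depend on $p_i$ and $q_i$.

\subsubsection{}

The open set $B^\circ=\{\varepsilon\prod\tau_i\ne0\}$ maps to $\cS_g$. The
same surgery applied to $\cX$ shows that the induced map to $\cM_g$ extends
to a map $B\to\cMb_g$. So the preimage of $Z$ has analytic closure in $B$.

This closure contains the original family, which is the arc $p_i=q_i=0$,
$\tau_i=\pm\tau_i(\varepsilon)$. Hence there is an irreducible analytic set
$Z_B\subset B$ through the origin, of codimension at most $c$, whose general
point lies in $B^\circ$ and maps to $Z$.

\subsection{}

Mumford's construction \cite{Mum} applies to the family $F$. Let $D$ be a
relative divisor of large degree in the smooth locus. The sum of residues
along $D$ is a nondegenerate quadratic form on $H^0(F_b(D)/F_b(-D))$. The
subspaces
$$
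H^0(F_b(D))\,,\qquad H^0(F_b/F_b(-D))
$$
are maximal isotropic, vary holomorphically, and meet in $H^0(F_b)$.

So, near any $b\in B$, there is a holomorphic map $\phi$ to
$\Lambda^2H^0(F_b)^*$, vanishing at $b$, whose corank computes $h^0$. To find
$d\phi(s,s')$, one extends $s$ to first order as a section of $F(D)$ and
takes the sum of the residues along $D$ of its product with $s'$.

\begin{Lemma}\label{l5}
If $\tau_i=0$ at $b$, then $\partial\phi/\partial\tau_i$ at $b$ is a nonzero
multiple of $\ev_{p_i}\wedge\ev_{q_i}$.
\end{Lemma}

\begin{proof}
By \eqref{handle}, the curve does not move to first order in $\tau_i$. Write
the extension of $s$, away from the node, as $s+\tau_i\dot s$. By
\eqref{rel}, the section $\dot s$ has, apart from its poles on $D$, the polar
parts
$$
\frac{\sqrt{-1}\,s(q_i)}{z-p_i}\,\sqrt{dz}\,,\qquad
-\frac{\sqrt{-1}\,s(p_i)}{z'-q_i}\,\sqrt{dz'}\,.
$$
By the residue theorem, the residues of $\dot s\,s'$ along $D$ add up to
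$$
\sqrt{-1}\,\big(s(p_i)s'(q_i)-s(q_i)s'(p_i)\big)\,.\qedhere
$$
\end{proof}

\subsection{}

\subsubsection{}

Let $V=H^0(F_0)$ and $N=\dim V$. Products of elements of $V$ are dualizing
forms on the partial normalization of the central curve at the $m$ nodes.
This is an irreducible curve of arithmetic genus $g-m$, and the products span
a space of dimension at least $2N-1$. Therefore
$$
N\le(g-m+1)/2\,.
$$

Let $m_1$ be the smallest integer satisfying \eqref{mbig}. From the bounds on
$m$ and $N$ we find that, for any $u\ge0$,
\begin{equation}\label{count}
3g\ge92c+25+48\sqrt{4c+1}+8u\quad\Longrightarrow\quad m\ge m_1+3c+u\,.
\end{equation}
For all $c\ge0$ we have
\begin{equation}\label{easy}
92c+25+48\sqrt{4c+1}\le120\,(c+1)\,.
\end{equation}
So the hypothesis of Theorem \ref{t1} gives $m\ge m_1+3c$.

\subsubsection{}

The set $Z_B\cap\{\varepsilon=0,\ \tau=0\}$ contains the origin and has
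codimension at most $c$ in the space of positions $(p_i,q_i)$. So it
dominates the positions of some $m-c$ handles. Choose a set $I$ of $m_1$ of
these. Choose a point $b_0$ of the intersection at which the pairs
$(p_i,q_i)$, $i\in I$, are general in the sense of Section \ref{s3}. Here we
regard $V$ as a space of functions by trivializing $F_0$ on a Zariski open
set.

Let $Z_1$ be an irreducible component, at $b_0$, of
$$
Z_B\cap\{\varepsilon=0,\ \tau_j=0\text{ for }j\notin I\}\,,
$$
and let $n_1$ be the general value of $h^0$ on $Z_1$. Fix all positions as
they are at $b_0$. This cuts out of $Z_1$ a germ of codimension at most $c$
at the origin of $\C^I$, on which $\corank\phi\ge n_1$.

By Lemma \ref{l5}, after rescaling the coordinates, we have
$\phi(\tau)=A_x(\tau)+O(\tau^2)$ on $\C^I$. The tangent cone of the germ has
the same dimension as the germ and lies in $\{\corank A_x\ge n_1\}$. Thus
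$\kappa(m_1,n_1)\le c$, and Proposition \ref{p1} gives
\begin{equation}\label{n1}
\binom{n_1}2\le2c\,.
\end{equation}

\subsubsection{}\label{sb1}

Project $Z_1$ to the coordinates $(p_i,q_i,\tau_i)$, $i\in I$, and take the
fiber through a general point. Along this fiber, $V_1=H^0(F_b)$ is a fixed
space of dimension $n_1$. The fiber has codimension at most $c$ in the space
of positions of the other handles. So it dominates the positions of
$m-m_1-c\ge2c$ of them. Choose a point $b_1$ of the fiber at which these
pairs are general.

Because the curve is irreducible, the forms $\ev_p\wedge\ev_q$ span
$\Lambda^2V_1^*$ as $p$ and $q$ vary in any two discs. By \eqref{n1}, any
$2c$ general ones already span. So, by Lemma \ref{l5}, $\phi$ is a submersion
at $b_1$.

This property is open. It therefore holds at some point of
$Z_B\cap B^\circ$, where $d\phi$ factors through the tangent space of
$\cS_g$. By Section \ref{sG}, $\psi_L$ is injective at the corresponding point
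of $Z$, and hence at the general point of $Z$. This completes the proof of
Theorem \ref{t1}.

\section{Proof of Theorem \ref{t3}}

\subsection{}

Set $n=r+1$ and $c=\binom n2$, so that $g\ge40n^2\ge40(c+2)$. By Corollary
\ref{c1}, $\cS_g^r$ has pure codimension $c$. A Pfaffian scheme of the
expected codimension is Cohen--Macaulay \cite{KL}.

Apply Theorem \ref{t1} to a divisor in $\cS_g^r$. At its general point,
$\phi$ is a submersion and $h^0=n$, because $\binom{n+2}2>c+1$. So $\cS^r_g$
is smooth in codimension one, and hence normal. It remains to prove
irreducibility.

\subsection{}

Consider the open subset of Cornalba's compactification \cite{Co} of $\cS_g$
on which all nodes are bounding. Its points are stable curves, possibly
reducible, with a theta characteristic on the normalization. Handles give
local charts on it, and $\phi$ and Lemma \ref{l5} are as before.

Call such a curve \emph{good} if the forms $\ev_p\wedge\ev_q$ of its nodes
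span $\Lambda^2(H^0)^*$, and still do so after any one of them is omitted.
Take a good curve with $h^0\ge n$ and $h^0\equiv n\bmod 2$. Near it, the
locus $\{h^0\ge n\}$ is the preimage, under a submersion, of the normal
variety of skew forms of corank at least $n$. So this locus is locally
irreducible. It is not contained in any divisor $\tau_j=0$, since
$(\phi,\tau_j)$ is also a submersion. We conclude:

\begin{enumerate}
\item[$(*)$] \emph{Such a good curve lies in the closure $\Zb$ of exactly one
component $Z$ of $\cS^r_g$. Every irreducible family through it with
$h^0\ge n$ is contained in $\Zb$.}
\end{enumerate}

\subsection{}

Set $\nu=\binom{n+1}2+1$ and $\ell=2n+4\nu=2n^2+4n+4$.

\begin{Lemma}\label{l6}
For each component $Z$ of $\cS^r_g$, there is a smooth spin curve $C_Z$ of
genus $g-\ell$, with $h^0=n$, such that $\Zb$ contains all curves obtained
from $C_Z$ by gluing $\ell$ pairs of points into bounding nodes.
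\end{Lemma}

\begin{proof}
We have $120(c+1)+8(\ell+1)=76n^2-28n+160\le120n^2$. So \eqref{count} and
\eqref{easy} apply with $u=\ell+1$. At the point $b_1$ of Section \ref{sb1},
we then have $2c+1$ unopened handles, any $2c$ of which make $\phi$ a
submersion, and a further set $J$ of $\ell$ unopened handles.

Near $b_1$, the locus $\{h^0\ge n\}\subset B$ is irreducible of codimension
$c$, and so it coincides with $Z_B$. Intersect it with
$\{\tau_j=0,\ j\in J\}$. The maps $(\phi,\varepsilon)$ and $(\phi,\tau_i)$,
$i\notin J$, are submersions on this slice. So, at a general point of the
intersection, $\varepsilon\ne0$, all handles outside $J$ are open, and
$h^0=n$.

The normalization of this curve is $C_Z$. The positions of the $\ell$ nodes
can be moved in an open set without changing $h^0$, and the lemma follows by
taking the closure.
\end{proof}

\subsection{}

Consider curves with two components, with normalizations $C$ and $R$ of genus
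$g-\ell$ and $2n+1$. Each component has $\nu$ nodes, and the two meet in
$2\nu$ further nodes. The arithmetic genus is $g$. All nodes are bounding,
the theta characteristic on $C$ has the parity of $n$, and the one on $R$ is
even. Fix a hyperelliptic curve $R_0$ of genus $2n+1$ with an even theta
characteristic having $n$ or $n+1$ sections.

Let the points on $C_Z$ in Lemma \ref{l6} collide so that a rational
component splits off. We get a curve of the above shape in $\Zb$, with
$C=C_Z$ and with $R$ degenerated to a rational curve with $2n+1$ bounding
nodes. For general positions of the nodes it is good, because $\nu>\binom
n2$.

Spin curves of given genus and parity form an irreducible moduli space
\cite{Co}. So, by $(*)$, $\Zb$ contains all curves with $C=C_Z$ and arbitrary
$R$.

Take $R=R_0$ and general nodes. We have
$$
\Lambda^2H^0=\Lambda^2H^0(C_Z)\,\oplus\,\big(H^0(C_Z)\otimes H^0(R_0)\big)
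\,\oplus\,\Lambda^2H^0(R_0)\,,
$$
and the three summands have dimensions less than $\nu$, $2\nu$, and $\nu$. So
this curve is good as well. By $(*)$ again, $\Zb$ contains all curves with
$R=R_0$ and arbitrary $C$.

This last family does not depend on $Z$ and has good members. Hence $Z$ is
unique, which completes the proof of Theorem \ref{t3}.

\begin{thebibliography}{99}

\bibitem{At} M.~Atiyah, \emph{Riemann surfaces and spin structures},
Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ \textbf{4} (1971), 47--62.

\bibitem{Be} L.~Benzo, \emph{Components of moduli spaces of spin curves with
the expected codimension}, arXiv:1307.6954.

\bibitem{Co} M.~Cornalba, \emph{Moduli of curves and theta-characteristics},
Lectures on Riemann surfaces (Trieste, 1987), World Scientific, 1989,
560--589.

\bibitem{Di} S.~Diaz, \emph{A bound on the dimensions of complete
subvarieties of $\cM_g$}, Duke Math.\ J.\ \textbf{51} (1984), 405--408.

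\bibitem{EOP} A.~Eskin, A.~Okounkov, and R.~Pandharipande, \emph{The theta
characteristic of a branched covering}, math/0312186.

\bibitem{F1} G.~Farkas, \emph{Gaussian maps, Gieseker-Petri loci and large
theta-characteristics}, math/0402042.

\bibitem{F2} G.~Farkas, \emph{Theta characteristics and their moduli},
arXiv:1201.2557.

\bibitem{GV} T.~Graber and R.~Vakil, \emph{Relative virtual localization and
vanishing of tautological classes on moduli spaces of curves}, math/0309227.

\bibitem{HT} R.~Haburcak and M.~Teixidor i Bigas, \emph{Some reducible and
irreducible Brill-Noether loci}, arXiv:2503.16255.

\bibitem{Har} J.~Harris, \emph{Theta-characteristics on algebraic curves},
Trans.\ Amer.\ Math.\ Soc.\ \textbf{271} (1982), 611--638.

\bibitem{HM} J.~Harris and D.~Mumford, \emph{On the Kodaira dimension of the
moduli space of curves}, Invent.\ Math.\ \textbf{67} (1982), 23--86.

\bibitem{Ja} T.~Jarvis, \emph{Torsion-free sheaves and moduli of generalized
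spin curves}, Compositio Math.\ \textbf{110} (1998), 291--333.

\bibitem{Jo} D.~Johnson, \emph{Spin structures and quadratic forms on
surfaces}, J.\ London Math.\ Soc.\ \textbf{22} (1980), 365--373.

\bibitem{KL} H.~Kleppe and D.~Laksov, \emph{The algebraic structure and
deformation of Pfaffian schemes}, J.\ Algebra \textbf{64} (1980), 167--189.

\bibitem{Lo} E.~Looijenga, \emph{On the tautological ring of $\cM_g$},
Invent.\ Math.\ \textbf{121} (1995), 411--419.

\bibitem{Mum} D.~Mumford, \emph{Theta characteristics of an algebraic
curve}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ \textbf{4} (1971), 181--192.

\bibitem{Na} D.~S.~Nagaraj, \emph{On the moduli of curves with
theta-characteristics}, Compositio Math.\ \textbf{75} (1990), 287--297.

\bibitem{Se} J.-P.~Serre, \emph{Rev\^etements \`a ramification impaire et
th\^eta-caract\'eristiques}, C.\ R.\ Acad.\ Sci.\ Paris \textbf{311} (1990),
547--552.

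\bibitem{T1} M.~Teixidor i Bigas, \emph{Half-canonical series on algebraic
curves}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{302} (1987), 99--115.

\bibitem{T2} M.~Teixidor i Bigas, \emph{The divisor of curves with a
vanishing theta-null}, Compositio Math.\ \textbf{66} (1988), 15--22.

\end{thebibliography}

\end{document}
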